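\documentclass[leqno,10pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sD}{\mathsf D}
\newcommand{\lge}{|\log\e|}

\title{The Alder--Wainwright long time tail for hard discs at low density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the deterministic dynamics of hard discs of diameter $\e$ at equilibrium, with mean free path of order one. We prove that the velocity autocorrelation of a tagged disc exceeds its linear Boltzmann approximation by $(1+o(1))\,\e/(8\pi(D+\nu)t)$, at all times $t$ between a multiple of $\log\lge$ and $\lge^{1/3}$. Here $D$ is the self-diffusion coefficient and $\nu$ the kinematic viscosity. This is the tail observed by Alder and Wainwright, in the low density form predicted by Dorfman and Cohen. The proof follows the disturbances created by a few particles inserted in the Gibbs state, and it rests on a closed inequality for the probability that two disturbances meet.
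\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider one particle in a classical gas at thermal equilibrium, and the correlation between its velocities at times $0$ and $t$. According to Boltzmann's theory this correlation decays exponentially. In simulations of hard discs and spheres, Alder and Wainwright \cite{AW} found instead a decay like $t^{-d/2}$ in dimension $d$. The momentum that the particle gives to the gas is conserved and spreads diffusively, and part of it comes back to the particle. In dimension two, at density $n$ and unit temperature, the predicted tail is
\begin{equation}\label{tail}
\frac1{8\pi n(D+\nu)t}.
\end{equation}
It was derived from hydrodynamic assumptions by Ernst, Hauge and van Leeuwen \cite{EHL}. Dorfman and Cohen \cite{DC} obtained it as the first correction to Boltzmann's theory at low density, by a formal summation of ring collisions (see \cite{PR} for a review). Since \eqref{tail} is not integrable, two-dimensional fluids are believed to have no finite transport coefficients.

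Divergences of this kind have been proved for stochastic models, such as lattice gases \cite{LRY} and diffusions in a random incompressible field \cite{TV,CHT}. For hard discs and spheres, the rigorous results on kinetic time scales concern the leading order. After Lanford's theorem \cite{La}, the linear Boltzmann equation for a tagged particle was derived for all times in \cite{BLLS}. A rate of convergence was given in \cite{BGS1} and improved to $\exp(-c\lge^{1-\alpha})$ in \cite{Fo}. The linearized equation was obtained for long times in \cite{BGS2,BGSS}, and the nonlinear equation in \cite{DHM} with an error equal to a small power of the diameter $\e$. In these units $n\simeq\e^{-1}$, so all these errors are much larger than \eqref{tail}. To our knowledge the tail has not been derived from the dynamics of any Hamiltonian fluid.

In this paper we compute the autocorrelation of the hard disc gas with an error $o(\e)$ on diverging times, and we prove the prediction of Dorfman and Cohen.

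\subsection{Definition of the system}
Let $\Lambda$ be a square two-dimensional torus of side at least $\lge^2$. All estimates are uniform in $\Lambda$. A configuration $\Xi$ is a finite set of particles $(x_i,v_i)\in\Lambda\times\R^2$ at mutual distances at least $\e$. Particles move freely until two of them, $(x,v)$ and $(x+\e\omega,v_*)$ with $\omega\in\mathbb S^1$, are in \emph{incoming contact}, meaning that $(v-v_*)\cdot\omega>0$. Their velocities then become
\[
v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega .
\]
The flow $\Xi\mapsto\Xi_t$ is defined almost everywhere, with finitely many collisions in finite time, all of them binary \cite{Al}.

Let $M(v)=(2\pi)^{-1}e^{-|v|^2/2}$. The Gibbs measure, with expectation $\E$, is the Poisson process of intensity $\e^{-1}M(v)\,dx\,dv$ conditioned on the absence of overlaps. It is invariant under the flow. For $z=(x,v)$, let $\chi_z(\Xi)$ be the indicator that no particle of $\Xi$ is at distance less than $\e$ from $x$. The definition gives the Georgii--Nguyen--Zessin identity
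\begin{equation}\label{GNZ}
\E\sum_{z\in\Xi}F(z,\Xi-z)=\e^{-1}\int \E\big[\chi_zF(z,\Xi)\big]M(v)\,dz ,
\end{equation}
and in particular $\E\chi_z=1-O(\e)$. With $\mathsf e_1$ the first basis vector and $\mathcal N$ the number of particles, the velocity autocorrelation is
\[
C_\e(t):=\frac1{\E\mathcal N}\,\E\sum_{i=1}^{\mathcal N}(v_i(0)\cdot\mathsf e_1)(v_i(t)\cdot\mathsf e_1).
\]

\subsection{The long time tail}
Set $d\kappa_v:=((v-v_*)\cdot\omega)_+M(v_*)\,dv_*d\omega$ and $\lambda(v):=\int d\kappa_v\asymp1+|v|$. The linear and the linearized Boltzmann operators are
\[
Lf(v)=\int\big(f(v')-f(v)\big)d\kappa_v,\qquad
\cL f(v)=\int\big(f(v')+f(v_*')-f(v)-f(v_*)\big)d\kappa_v .
\]
They are self-adjoint and nonpositive on $L^2(M)$. The kernel of $\cL$ is spanned by $1,v,|v|^2$, and that of $L$ by $1$. The operator $\cL$ has a spectral gap \cite{BM}, and so has $L$, whose Dirichlet form controls that of $\cL$. The jump kernel of $L$ is locally bounded below and $L|v|^2\le C-\gamma|v|^2$. Harris' theorem \cite{MT} therefore gives
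\begin{equation}\label{Harris}
|e^{tL}f(v)|\le Ce^{-\gamma t}(1+|v|^2)\qquad\text{if }|f|\le1+|v|^2\text{ and }\textstyle\int fM=0 .
\end{equation}
With $\psi_t:=e^{tL}(v\cdot\mathsf e_1)$ and $\mathsf s(v):=(v\cdot\mathsf e_1)(v\cdot\mathsf e_2)$, we define
\[
C_0(t):=\langle\psi_0,\psi_t\rangle,\qquad D:=\int_0^\infty C_0(t)\,dt,\qquad \nu:=\langle\mathsf s,(-\cL)^{-1}\mathsf s\rangle .
\]

\begin{theorem}\label{main}
There are constants $C,\gamma>0$ such that, for $\e$ small enough and $1\le t\le\lge^{1/3}$,
\[
\Big|C_\e(t)-C_0(t)-\frac{\e}{8\pi(D+\nu)t}\Big|\le C\e\Big(t^{-3/2}+\lge^Ce^{-\gamma t}\Big).
\]
\end{theorem}

\begin{corollary}
Let $t_\e:=A\log\lge$ with $A$ large enough. As $\e\to0$, uniformly for $t_\e\le t\le\lge^{1/3}$,
\[
C_\e(t)-C_0(t)=\frac{(1+o(1))\,\e}{8\pi(D+\nu)t},\qquad
\int_{t_\e}^t(C_\e-C_0)(s)\,ds=\e\,\frac{\log(t/t_\e)+o(1)}{8\pi(D+\nu)} .
\]
\end{corollary}

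The second formula is the logarithmic divergence of the Green--Kubo integral at first order in the density.

\begin{remark}
As in \cite{DC}, the tail appears as the leading correction to $C_0$, which is still the larger term in our time window. We say nothing about $t\to\infty$ at fixed $\e$, where a decay like $1/(t\sqrt{\log t})$ is expected \cite{WAG}. In dimension three the tail is of second order in $\e$, and our estimates do not reach it.
\end{remark}

\noindent\textbf{Notations.} The positive constants $C$ and $\gamma$ are absolute and may change from line to line. The bracket $\langle\cdot,\cdot\rangle$ is the scalar product with Maxwellian weight. We write $g^\perp$ for the rotation of $g$ by $\pi/2$, and $g\wedge g'=g^\perp\cdot g'$. The following parameters are fixed once and for all:
\[
T=\lge^{1/3},\quad V=\lge^{3/5},\quad \tau_0=\e^{9/10},\quad\theta=\e^{1/2},\quad\eta=\e^{1/1000}.
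\]

\subsection{Strategy of the proof}
We let the gas evolve on its own, so that it is at equilibrium at all times, and we insert a few particles in it. Each of them creates a \emph{disturbance}, which is the difference between the evolutions with and without it. Disturbances add up exactly until two of them touch. (Difference operators of this kind were used for mean field systems in \cite{Du}.)

Suppose that the disturbances of $a$ and $b$ touch, and that $a$ first meets a particle of the gas. This collision replaces $a$ by three inserted particles: the two outgoing ones, and the gas particle as it would have continued. By additivity, either one of these three touches $b$, or the two outgoing ones touch each other. Thus the probability that a pair touches is bounded by an integral of the same probability for other \emph{pairs}. The hierarchy closes, and Gronwall's lemma gives the bound $\e^{1-o(1)}$.

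The tail is produced by a single touch, between the tagged particle and the disturbance of a former collision partner. To isolate it we prove that two touches have probability $o(\e)$. This is again a closed system, with at most four particles. We stop its expansion at the first degenerate configuration and use the invariance of the Gibbs measure to estimate what is left, a technique found in \cite{BGSS,LB}. Clusters of three particles at microscopic distance need a separate argument. They do contribute at order $\e$, up to logarithms, but their contribution decays exponentially in time.

Section \ref{S2} sets up the insertion formalism and splits $C_\e-C_0$ into a ring term and three remainders. Section \ref{S3} treats one touch. Two of the remainders are bounded in Section \ref{S4}, and the third in Section \ref{S5}. The ring term is computed in Section \ref{S6}.

\section{Insertion of particles in the equilibrium gas}\label{S2}

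\subsection{Disturbances}
A \emph{probe} is a labelled particle $a=(x_a,v_a)$ which does not belong to the gas. For a set $A$ of probes, $A(s)$ denotes its free flight and $\chi_A=\prod_{a\in A}\chi_a$. We identify a configuration with the sum of the Dirac masses at its labelled states. If $\chi_A=1$ and the probes of $A$ do not overlap, the \emph{disturbance} of $A$ is the signed measure
\[
\Delta_A(t):=(\Xi+A)_t-\Xi_t .
\]

\begin{definition}
Fix a horizon $\tau\le T$. Two sets $A$ and $B$ \emph{touch}, written $A\sim B$, if for some $t\in(0,\tau]$ an atom of $\Delta_A(t^-)$ and an atom of $\Delta_B(t^-)$ are in incoming contact. A \emph{double event} is an event of one of the forms
\[
\cJ(a,b;c,d)=\{a\sim b,\ c\sim d\}\ \text{ with }\{a,b\}\ne\{c,d\},\qquad \cT(a,b;c)=\{a\sim b,\ \{a,b\}\sim c\}.
\]
Its \emph{edges} are $\{a,b\}$ and $\{c,d\}$ in the first case, and $\{a,b\}$ in the second. For an event $\mathcal A$ involving a set $Z$ of probes, we put $\PP[\mathcal A]:=\E[\chi_Z\ind_{\mathcal A}]$.
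\end{definition}

By translation and Galilean invariance, $\Delta_a$ is almost surely defined for every single probe $a$. The larger sets inserted below are built by free flights, collisions, deletions and adjunctions of particles, with integration over the times and the adjoined particles. The usual change of variables to the collision cylinder shows that these operations pull null sets back to null sets. All evolutions are therefore defined for almost all values of the integration variables, and our statements are understood in this sense.

\begin{lemma}\label{super}
If $A\not\sim B$, then $\Delta_{A+B}=\Delta_A+\Delta_B$ on $[0,\tau]$.
\end{lemma}
\begin{proof}
As observed in \cite{Bo}, a configuration $m$ evolves by free transport and by jumps $m(t)-m(t^-)=Q(m(t^-),m(t^-))$, with $Q$ symmetric and bilinear. Here $Q(\delta_a,\delta_b)=\frac12(\delta_{a'}+\delta_{b'}-\delta_a-\delta_b)$ if $a,b$ are in incoming contact with outgoing states $a',b'$, and $Q(\delta_a,\delta_b)=0$ otherwise. If $\Delta_{A+B}-\Delta_A-\Delta_B$ vanishes at $t^-$, its jump at $t$ is $2Q(\Delta_A,\Delta_B)=0$. We conclude by induction over the finitely many jump times.
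\end{proof}

In particular
\begin{equation}\label{split}
\{a,b\}\sim c\ \Longrightarrow\ a\sim c,\ \text{ or }b\sim c,\ \text{ or }\cT(a,b;c).
\end{equation}
Moreover, if no double event occurs among three probes, then at most one pair of them touches. The disturbance of the triple is then the sum of those of its \emph{blocks}, namely this pair, if there is one, and the remaining singletons.

\subsection{Duhamel formula}
Given a probe $a=(x,v)$ and parameters $(v_*,\omega)$ distributed according to $d\kappa=d\kappa_v$, the \emph{children} of $a$ are
\[
a^0=(x+\e\omega,v_*),\quad a^1=(x,v'),\quad a^2=(x+\e\omega,v_*'),\quad a^3=(x-\e\omega,v_*).
\]
We call \emph{twins} any two of $a^0,a^1,a^2$, and also the pair $(a,a^3)$. The twins $(a^1,a^2)$ and $(a,a^3)$ are in outgoing contact, and we call them \emph{outgoing twins}.

Let $H_\tau(Z)$ be a bounded function of the configurations $(\Xi+A)_\tau$ for some subsets $A\subset Z$, or the indicator of some touches between subsets of $Z$. Let $\sigma\le\tau$. Suppose that the free flight during $(0,\sigma)$ produces no contact between probes that are inserted together or whose touching is tested. Then
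\begin{multline}\label{Duh}
\E[\chi_ZH_\tau(Z)]=\E[\chi_{Z(\sigma)}H_{\tau-\sigma}(Z(\sigma))]\\
+\sum_{a\in Z}\int_0^\sigma ds\int d\kappa\ \E\Big[\chi_{Z(s)}\big(\chi_{a^0}H^{\rm in}_{\tau-s}-\chi_{a^3}H^{\rm out}_{\tau-s}\big)\Big].
\end{multline}
In such integrals the probes are always taken at time $s$. The \emph{entry} term $H^{\rm in}$ is computed in the gas $\Xi+a^0$, with $a,a^0$ replaced by $a^1,a^2$ in every evolution containing $a$. The \emph{exit} term $H^{\rm out}$ is computed in the gas $\Xi+a^3$. A term is omitted if the new particle overlaps another probe. If a contact occurs at time $\sigma$, the first term on the right is a left limit.

To prove \eqref{Duh}, note that $s\mapsto\chi_{Z(s)}(\Xi_s)H_{\tau-s}(\Xi_s,Z(s))$ is constant except when a particle of $\Xi_s$ crosses the circle of radius $\e$ around a probe. We sum its jumps and take the expectation. Since $\Xi_s$ has the Gibbs law, the mean sum over the crossings is a flux integral over these circles. By \eqref{GNZ}, the factor $\e$ in their length cancels the activity $\e^{-1}$.

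We mark with a $+$ the disturbances and touches in $H^{\rm in}$. Thus
\[
\Delta_A^+=\Delta_{a^0+A}-\Delta_{a^0}\quad\text{if }a\notin A,\qquad \Delta_A^+=\Delta_{a^1+a^2+(A-a)}-\Delta_{a^0}\quad\text{if }a\in A .
\]
If $a\notin A$ and $a^0\not\sim A$, then $\Delta^+_A=\Delta_A$. Together with \eqref{split} this gives, for $b,c\neq a$,
\begin{align}
a\sim^+b\ &\Longrightarrow\ a^j\sim b\text{ for some }j\le2,\ \text{ or }\cT(a^1,a^2;b),\label{e1}\\
b\sim^+c\ &\Longrightarrow\ b\sim c,\ \text{ or }\cJ(a^0,b;a^0,c),\ \text{ or }\cT(a^0,b;c),\ \text{ or }\cT(a^0,c;b).\label{e2}
\end{align}

\subsection{Velocity cutoff and iteration}
For a set $Z$ of probes let $\varpi(Z):=\exp\frac18\big(\sum_{a\in Z}|v_a|^2-V^2\big)$. We call $Z$ \emph{slow} if $\varpi(Z)\le1$. For functions of $Z$ we write
\[
X\lesssim Y\quad\text{if}\quad X\le e^{CVT}(Y+\varpi(Z)),\qquad\qquad X=\tO(Y)\quad\text{if}\quad|X|\lesssim Y .
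\]
The factor $e^{CVT}=\e^{-o(1)}$ absorbs all powers of $\lge$, and the $L^2(M)$ norm of $\varpi$ is smaller than any power of $\e$.

Every function estimated below is bounded by $e^{CVT}$ times a polynomial in the velocities, hence is $\tO(0)$ when $Z$ is not slow. If $Z'$ is obtained from $Z$ by replacing a probe with one child or with twins, and possibly deleting other probes, then $\varpi(Z')\le\varpi(Z)e^{|v_*|^2/4}$. So $\int\varpi(Z')d\kappa\le CV\varpi(Z)$ for slow $Z$. Consequently the sets $Z'$ which are not slow contribute $\tO(0)$, and so does the region $|v_*|>V$. From now on we assume that $Z$ is slow and that $|v_*|\le V$.

\begin{lemma}\label{iter}
Let $\mathcal S$ be a family of slow sets and $\Psi\ge0$ a function of the velocities. Suppose that, for $Z\in\mathcal S$ and $\tau\le T$, we have $0\le F\le e^{CVT}$ and
\[
F(\tau,Z)\le\tO(\Psi(Z))+\sum_{Z'}\int_0^\tau ds\int_{Z'\in\mathcal S}F(\tau-s,Z')\,d\kappa,\qquad\int_{Z'\in\mathcal S}\Psi(Z')\,d\kappa\le CV\Psi(Z),
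\]
with a bounded number of sets $Z'$ as above, possibly moved by a free flight. Then $F\lesssim\Psi$ on $\mathcal S$.
\end{lemma}
\begin{proof}
The $n$-th iterate carries a factor $(CVT)^n/n!$. After $\lge^2$ iterations the remainder is $\tO(0)$.
\end{proof}

All our probes descend from a single one through such iterations. They stay in a set of diameter $O(VT)$, and we treat them as points of the plane.

Write $v_*=v+r_1\omega+r_2\omega^\perp$, so that $d\kappa\le CV\,d\omega\,dr_1dr_2$. The velocities of the children are
\begin{equation}\label{rect}
w_0=w_3=v+r_1\omega+r_2\omega^\perp,\qquad w_1=v+r_1\omega,\qquad w_2=v+r_2\omega^\perp .
\end{equation}
With $n=(w-v)/|w-v|$, their densities under $d\kappa_v$ satisfy
\begin{equation}\label{kern}
\mathsf k_0(v,w)=2|w-v|M(w),\qquad \mathsf k_1(v,w)=\frac{e^{-(w\cdot n)^2/2}}{\sqrt{2\pi}},\qquad \mathsf k_2(v,w)\le C\frac{1+|v\cdot n^\perp|}{|w-v|}e^{-(w\cdot n)^2/2}.
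\end{equation}
Each has mass at most $CV$ and is bounded by $CV(1+|w-v|^{-1})$. Hence, for any $u\in\R^2$,
\begin{equation}\label{riesz}
\int|w_j-u|^{-3/2}d\kappa\le CV\big(1+|v-u|^{-1/2}\big),\qquad\int|v_*-u|^{-3/2}d\kappa\le CV.
\end{equation}

\subsection{Decomposition of the autocorrelation}
Let $z=(x,v)$ be the tagged probe and $\varphi(v):=(v\cdot\mathsf e_1)\ind_{|v|\le V}$. For $A\ni z$, let $G_\tau(A)$ be the value of $\varphi$ at the velocity of the tagged particle in $(\Xi+A)_\tau$. For a second probe $y$, with velocity $w$, set
\[
\sD(z,y):=G_\tau(z+y)-G_\tau(z),\qquad u(\tau,v):=\E[\chi_zG_\tau(z)],\qquad r(\tau;z,y):=\E[\chi_z\chi_y\sD(z,y)].
\]
For a function $f$ of a pair let $\fB f(v):=\int\big(f(z^1,z^2)-f(z,z^3)\big)d\kappa_v$. Formula \eqref{Duh} for $G_\tau(z)$ reads
\begin{equation}\label{equ}
\partial_\tau u=Lu+\fB r+R^{\rm stat},\qquad u(0)=(\E\chi_z)\varphi,\qquad R^{\rm stat}:=-\fB\,\E[\chi_z(1-\chi_y)G_\tau(z)].
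\end{equation}

We compare $u$ with $u_0(\tau):=e^{\tau L}\varphi$, and $r$ with its ring approximation $r_0$. Put $\bar\lambda=\lambda(v)+\lambda(w)$ and
\[
Kf(z,y):=\int f(z^1,y)\,d\kappa_v+\int\big(f(z,y^1)+f(z,y^2)-f(z,y^0)\big)d\kappa_w .
\]
Let $\sigma\in(0,\infty]$ be the time of incoming contact of $z(s)$ and $y(s)$, and $v'$ the velocity that this collision would give to $z$. Then $r_0$ is defined by iterating
\begin{equation}\label{r0}
r_0(\tau;z,y)=\ind_{\sigma\le\tau}e^{-\bar\lambda\sigma}\big(u_0(\tau-\sigma,v')-u_0(\tau-\sigma,v)\big)+\int_0^\tau e^{-\bar\lambda s}Kr_0(\tau-s;z(s),y(s))\,ds .
\end{equation}
Let $|K|$ be $K$ with plus signs and $W=(1+|v|^2)(1+|w|^2)$. Conservation of energy gives $|K|W\le(\bar\lambda+C)W$. So the series converges absolutely and $|r_0|\le CVe^{C\tau}W$.

Set $r_1:=r-r_0$, extended by zero to negative times, and
\[
R^{\rm ring}:=\fB r_0(\tau),\qquad R^{\rm rec}:=\fB\big[r_1(\tau-\tau_0;z(\tau_0),y(\tau_0))\big],\qquad R^{\rm loc}:=\fB r_1(\tau)-R^{\rm rec}.
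\]
By \eqref{GNZ} and stationarity, $(\E\chi_z)C_\e(t)=\langle\psi_0,u(t)\rangle+O(\e^2)$, the error being due to the cutoff in $\varphi$. Solving \eqref{equ} we obtain
\begin{equation}\label{decomp}
C_\e(t)-C_0(t)=\frac1{\E\chi_z}\int_0^t\big\langle\psi_{t-\tau},(R^{\rm ring}+R^{\rm stat}+R^{\rm loc}+R^{\rm rec})(\tau)\big\rangle d\tau+O(\e^2).
\end{equation}

\section{Estimation of simple recollisions}\label{S3}

This section bounds the probability of one touch. Let $h(a,b)$ be the indicator that $|x_a(s)-x_b(s)|\le\e$ for some $s>0$, and let
\[
q(a,b):=\e\big(1+|v_a-v_b|^{-1}\big).
\]
Note that $h=0$ for outgoing twins. We abbreviate $\int_0^Tds\int d\kappa$ to $\iint$.

\begin{prop}\label{pair}
We have $\PP[a\sim b]\le h(a,b)+\tO(q(a,b))$ and $\iint\PP[a\sim^+b]\lesssim q(a,b)$.
\end{prop}
\begin{proof}
Let $\ell=|x_a-x_b|$. If $h(a^j,b)=1$, then $w_j$ lies in a strip of width $CV\e/\ell$ around the line $v_b+\R(x_b-x_a)$. By \eqref{kern}, and then by integration along the free flight,
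\begin{equation}\label{aim}
\int h(a^j,b)\,d\kappa\le\lge^C\min(1,\e/\ell),\qquad\iint h(a^j,b)\le\lge^Cq(a,b).
\end{equation}
Since $|w_1-w_2|=|v_*-v|$, estimate \eqref{riesz} gives
\begin{equation}\label{Kq}
\int\big(q(a^j,b)+q(a^1,a^2)+q(a,a^3)\big)d\kappa\le CVq(a,b).
\end{equation}
If $h(a,b)=0$, apply \eqref{Duh} with $\sigma=\tau$ and drop the exit terms. By \eqref{e1}, in all cases
\[
\PP[a\sim b]\le h(a,b)+\int_0^\tau ds\int d\kappa\Big(\sum_{j=0}^2\PP[a^j\sim b]+\PP[a^1\sim a^2]\Big)+(a\leftrightarrow b).
\]
Lemma \ref{iter} applies to $F=(\PP[a\sim b]-h(a,b))_+$ with $\Psi=q$. The second claim follows from the first, with \eqref{e1}, \eqref{aim} and \eqref{Kq}.
\end{proof}

\begin{prop}\label{triple}
Suppose that $a$ and $b$ collide under free flight at time $\sigma$, with outgoing states $a',b'$. Then, with $\hat q:=h+q$,
\[
\PP[\cT(a,b;c)]\lesssim q(a,b)+\hat q(a,c)+\hat q(b,c)+\hat q(a',c(\sigma))+\hat q(b',c(\sigma)).
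\]
\end{prop}
\begin{proof}
Call $S$ the right hand side, and $\Psi$ the same sum without the indicators $h$. We may assume $h(a,c)=h(b,c)=0$. Apply \eqref{Duh} up to $\min(\sigma,\tau)$ and drop the exit terms. At time $\sigma$ the event implies $a'\sim b'$, $a'\sim c$ or $b'\sim c$. After an entry at $a$ or $b$ it implies $a\sim^+b$. After an entry at $c$, Lemma \ref{super} shows that it implies
\[
c^0\sim a,\quad\text{or }c^0\sim b,\quad\text{or }c^1\sim c^2,\quad\text{or }\cT(a,b;c^j)\text{ for some }j\le2 .
\]
By Proposition \ref{pair},
\[
\PP[\cT(a,b;c)]\le\tO(S)+\sum_{j\le2}\int_0^{\min(\sigma,\tau)}ds\int d\kappa\ \PP[\cT(a,b;c^j)] .
\]
If a child $c^j$ created at time $s<\sigma$ satisfies $h(a',c^j(\sigma))=1$, its velocity lies within $2\e/(\sigma-s)$ of a fixed line. The same holds for $b'$, so
\begin{equation}\label{aim2}
\iint_{s<\sigma}\big(h(a',c^j(\sigma))+h(b',c^j(\sigma))\big)\lesssim\e .
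\end{equation}
By \eqref{aim}, \eqref{Kq} and \eqref{aim2}, the first iterate of $S$ is $\tO(\Psi)$. We conclude as in Lemma \ref{iter}.
\end{proof}

\begin{corollary}\label{first}
For $\tau\le T$, and for a pair without overlap in the last estimate,
\[
|u-u_0|\lesssim\e,\qquad|r_0(\tau)|\le CV^2e^{-\gamma\tau}h+\tO(q),\qquad|r_1|\lesssim q .
\]
\end{corollary}
\begin{proof}
The difference $\sD(z,y)$ vanishes unless $z\sim y$, so $|r|\lesssim h+q$. Hence $|\fB r|+|R^{\rm stat}|\lesssim\e$, and the first bound follows from \eqref{equ} and Lemma \ref{iter}. The first term of \eqref{r0} is bounded with \eqref{Harris}. The iteration of Proposition \ref{pair} gives $\int_0^\tau|Kr_0|\,ds\lesssim q$, which proves the second bound.

The third bound follows at once if $h(z,y)=0$. Otherwise apply \eqref{Duh} to $r$ up to $\min(\sigma,\tau)$. If $\sigma\le\tau$, the outgoing pair touches with probability $\tO(q)$, so the term at time $\sigma$ equals $u_0(\tau-\sigma,v')-u_0(\tau-\sigma,v)+\tO(q)$. The entry terms contribute $\tO(q)$ by Proposition \ref{pair}. For an exit at $a\in\{z,y\}$, we have $H^{\rm out}=\sD(z,y)$ unless $a^3\sim z$ or $a^3\sim\{z,y\}$. These events contribute $\tO(q)$, by \eqref{split}, Propositions \ref{pair} and \ref{triple}, and \eqref{aim}--\eqref{aim2}. Removing $\chi_{a^3}$ costs $\tO(\e)$. Thus $r$ satisfies
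\[
r(\tau)=\ind_{\sigma\le\tau}\big(u_0(\tau-\sigma,v')-u_0(\tau-\sigma,v)\big)-\bar\lambda\int_0^{\min(\sigma,\tau)}r(\tau-s;z(s),y(s))\,ds+\tO(q).
\]
By \eqref{r0}, $r_0$ satisfies the same relation. Gronwall's lemma ends the proof.
\end{proof}

\section{Estimation of local clusters}\label{S4}

We now bound the two remainders in which all the probes are at almost microscopic distance.

\begin{prop}\label{loc}
For $2\theta\le\tau\le T$,
\[
|R^{\rm stat}(\tau)|+|R^{\rm loc}(\tau)|\le\e\lge^Ce^{-\gamma\tau}+\tO(\e^{6/5}).
\]
For $\tau\le2\theta$ both terms are $\tO(\e)$.
\end{prop}

\begin{definition}
A \emph{local cluster} around a probe $p$ is a set $B$ without overlap, of one of the following kinds, considered with the measure $m$ on its parameters.
\begin{itemize}
\item Create twins $(a,b)$ from $p$, let them fly for a time $s\le\tau_0$, and create children of $a$; here $dm=d\kappa\,ds\,d\kappa$. The set $B$ is one of $\{a^0\}$, $\{a^1,a^2\}$, $\{a,a^3\}$, $\{a^0,b\}$, $\{a^3,b\}$. If $(a,b)$ are outgoing twins, it may also be $\{a^1,a^2,b\}$ or $\{a,a^3,b\}$.
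\item Choose $\zeta$ with $\e\le|x_\zeta-x_p|\le2\e$; here $dm=\e^{-1}M(v_\zeta)d\zeta$. The set $B$ is $\{\zeta\}$ or $\{\zeta,p\}$.
\end{itemize}
Let $B_t$ be the hard disc evolution of $B$ alone in the plane. We say that $B$ is \emph{dispersed} if its final relative speeds are all at least $\e^{1/4}$.
\end{definition}

The mass of $m$ is $\tO(\tau_0)$. We denote by $\mathcal R(p,c):=v_c+\R_+(x_c-x_p)$ the ray of the velocities which aim at $c$ from $x_p$.

\begin{lemma}\label{cluster}
\emph{(i)} The clusters which are not dispersed have measure $\tO(\e^{6/5})$.

\emph{(ii)} If $B$ is dispersed and contains the tagged probe, whose velocity in $B_\theta$ is $v^B$, then $\E[\chi_BG_\tau(B)]=u_0(\tau-\theta,v^B)+\tO(\e^{1/2})$ for $\tau\ge\theta$.

\emph{(iii)} If $|x_c-x_p|\ge\eta^2/2$ and $\operatorname{dist}(v_p,\mathcal R(p,c))\ge\eta^5$, then $\int\PP[B\sim c]\,dm\lesssim\e^{11/10}$.
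\end{lemma}

\begin{proof}[Proof of Proposition \ref{loc}]
The bound $\tO(\e)$ follows from Corollary \ref{first} and its proof. Let $\tau\ge2\theta$. The mean number of pairs of gas particles overlapping $y$ is $O(\e^2)$, so \eqref{GNZ} gives
\[
\E[\chi_z(1-\chi_y)G_\tau(z)]=\e^{-1}\int_{|x_\zeta-x_y|<\e\le|x_\zeta-x|}\E[\chi_z\chi_\zeta G_\tau(z+\zeta)]M(v_\zeta)\,d\zeta+O(V\e^2).
\]
The bound on $R^{\rm stat}$ follows from (i), (ii) and \eqref{Harris}.

Next let $(z,y)$ be outgoing twins. By \eqref{Duh}, $r(\tau;z,y)-r(\tau-\tau_0;z(\tau_0),y(\tau_0))$ is an integral over $s\le\tau_0$ of terms $G(B)-G(B')$, where $B$ and $B'$ are local clusters. Superfluous factors $\chi$ cost $\tO(\e\tau_0)$. By (i) and (ii), up to a total error $\tO(\e^{6/5})$ after applying $\fB$, each term can be replaced by
\[
u_0(\tau-s-\theta,v^B)-u_0(\tau-s-\theta,v^{B'}).
\]
This is at most $CV^2e^{-\gamma\tau}$. It vanishes unless a new child satisfies $h=1$ with the other twin, since otherwise no collision occurs in $B$ or $B'$. By \eqref{aim} this has measure at most $\lge^Cq(z,y)$, and $\int q(z,y)\,d\kappa\le CV\e$.

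The corresponding increment of $r_0$ is $\int_0^{\tau_0}(K-\bar\lambda)r_0\,ds$. It obeys the same bound, by Corollary \ref{first} and \eqref{aim}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cluster}]
The cluster starts within a distance $R=CV\tau_0$ of $x_p$. Illner's functional $\sum_{b\in B}|x_b(t)-x_p-tv_b(t)|^2$ is constant between collisions and decreases at each of them \cite{Il}. So
\begin{equation}\label{Illner}
x_b(t)=x_p+tv_b(t)+O(R),\qquad v_b(\theta)=v_b(\infty)+O(R/\theta).
\end{equation}
The second estimate holds because $(x_b(t)-x_p)/t$ has derivative $O(R/t^2)$. Note that $R/\theta\ll\e^{1/4}$.

Replace each Maxwellian in $m$ by the indicator of a ball of radius $CV$ around $v_p$. This gives a measure $\bar m\ge m$ of mass $\tO(\tau_0)$. In the frame of $p$, it does not depend on $p$ and is invariant under rotations.

(i) For two probes the relative speed is conserved, and it is less than $\e^{1/4}$ on a set of measure $\tO(\tau_0\e^{1/2})$. For three probes, integrate also over $|x_p|\le R$, $|v_p|\le V$ and $t\in(0,\tau_0)$. Each of the two collision cylinders has Jacobian $\e$ times the flux factor. Hence the map from all these parameters to $B_t$ locally sends $\e^2dx_pdv_p\,d\bar m\,dt$ to Lebesgue measure. Its multiplicity is bounded, because three identical discs in the plane collide at most four times \cite{MC}.

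Now apply the flow for a time $\theta$, and then the backward free flight for a time $\theta$. This map is injective and preserves Lebesgue measure. By \eqref{Illner} it sends the non-dispersed clusters to configurations with positions $O(R)$, speeds $O(V)$ and one relative speed at most $2\e^{1/4}$. Their volume is $\tO(R^6\e^{1/2})$. So the measure to be estimated is $\tO\big(R^6\e^{1/2}/(\e^2R^2\tau_0)\big)=\tO(\e^{6/5})$.

(ii) By the flux formula, a gas particle meets $B_t$ before time $\theta$ with probability $O(V\theta)$. Outside this event $(\Xi+B)_\theta=\Xi_\theta+B_\theta$, and $\Xi_\theta$ has the Gibbs law. By \eqref{Illner}, all the pairs of $B_\theta$ recede from each other with relative speed at least $\e^{1/4}/2$. They touch with probability $\tO(\e^{3/4})$ by Proposition \ref{pair}. We conclude by Lemma \ref{super} and Corollary \ref{first}.

(iii) Let $B$ be dispersed. The same argument gives $\PP[B\sim c]\lesssim\e^{1/2}$, unless some $b\in B_\theta$ has $h=1$, or relative speed at most $\e^{1/2}$, with the probe $c$ taken at the same time. In that case $v_b$ is within $CV^2\theta\eta^{-2}$ of $\mathcal R(p,c)$, and hence $|v_b-v_p|\ge\eta^5/2$. Rotating the cluster moves $v_b$ uniformly on a circle centred at $v_p$. A strip of width $\delta$ contains a fraction at most $C(\delta/\varrho)^{1/2}$ of a circle of radius $\varrho$. The exceptional clusters thus have measure $\tO(\tau_0\e^{1/4}\eta^{-4})$, which is $\tO(\e^{11/10})$.
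\end{proof}

\section{Estimation of double recollisions}\label{S5}

It remains to show that the ring approximation is accurate once the twins have separated.

\begin{prop}\label{rec}
For $\tau\le T$ we have $|R^{\rm rec}(\tau)|\lesssim\e\eta^{1/6}$.
\end{prop}

\subsection{Safe states}
We first check that the family of double events is closed under entries.

\begin{lemma}\label{closure}
A double event after an entry at $a$ implies a double event in $\Xi$ among the other probes and at most two of $a^0,a^1,a^2$. If two children form an edge, or both appear in an event $\cT$, they are $a^1$ and $a^2$.
\end{lemma}
\begin{proof}
For $\cJ$, apply \eqref{e1} or \eqref{e2} to each edge. We get either a double event directly, or two distinct touching pairs.

For $\cT(a,b;c)$, by \eqref{e1} we may assume that $a^j\sim b$ for some $j$. If $a^0\sim c$ we have an event $\cJ$. Otherwise $\{a^1,a^2,b\}\sim c$. Then either a double event occurs among $a^1,a^2,b$, or one of their blocks touches $c$. A block with two elements gives an event $\cT$. A singleton gives an event $\cJ$, together with $a^j\sim b$.

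For $\cT(b,c;a)$, by \eqref{e2} we may assume that $b\sim c$. If $\cT(b,c;a^0)$ fails, then $\Delta^+_{b+c}=\Delta_{b+c}$ and $\{b,c\}\sim\{a^1,a^2\}$. This implies $\cJ(b,c;a^1,a^2)$, $\cT(b,c;a^1)$ or $\cT(b,c;a^2)$.
\end{proof}

A \emph{state} is a pair $(z,y)$, which is its own edge, or a double event together with its probes. The \emph{successors} of a double event are those of Lemma \ref{closure}. The successors of $(z,y)$ are the pair itself, the pairs occurring in $K$, and the double events on the triples obtained by replacing $z$ or $y$ with its outgoing twins.

\begin{definition}
Write $x_{ab}=x_a-x_b$ and $g_{ab}=v_a-v_b$. A slow state is \emph{safe} if, for all distinct probes $a,b,c$,
\begin{itemize}
\item[(S1)] $|g_{ab}|\ge\eta$;
\item[(S2)] $|g_{ab}\wedge g_{ac}|\ge\eta^4$ and $|g_{ab}\cdot g_{ac}|\ge\eta^4$;
\item[(S3)] either $|x_{ab}\wedge g_{ab}|\ge\eta^4$, or the pair is \emph{radial}: $|x_{ab}-tg_{ab}|\le\e$ for some $t\ge\tau_0$.
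\end{itemize}
The transition from a safe state $Z(s)$ to a successor $Z'$ is \emph{regular} if the probes of $Z(s)$ are at mutual distances at least $\eta^2$ and $Z'$ satisfies (S1)--(S3), the new twins being exempt from (S3).
\end{definition}

Safety is preserved by forward free flight. After a regular transition to a slow state $Z'$, the state $Z'(\tau_0)$ is safe. Each pair in a safe state satisfies
\begin{equation}\label{safe}
h(a,b)=0,\qquad|x_{ab}|\ge\tau_0\eta/2,\qquad\operatorname{dist}(v_a,\mathcal R(a,b))\ge\eta^5 .
\end{equation}
If the pair is not radial, then $|x_{ab}|\ge\eta^5$ and $v_a$ is at distance at least $\eta^5$ from the whole line containing $\mathcal R(a,b)$.

Set $\Psi(Z):=\lge+\sum_{a\ne b}|g_{ab}|^{-1}$. By \eqref{rect}, \eqref{riesz} and (S1), $\int_{\rm reg}\Psi(Z')\,d\kappa\le CV\Psi(Z)$. The logarithm accounts for the twins with relative speed $|r_1|$ or $|r_2|$.

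\begin{prop}\label{step}
Let $Z$ be safe, $Z'$ a successor and $\{a,b\}$ an edge of $Z'$. The irregular transitions satisfy
\begin{equation}\label{s1}
\iint_{\rm irr}1\lesssim\eta^{1/2},\qquad\iint_{\rm irr}q(a,b)\lesssim\e\eta^{1/6}\Psi(Z).
\end{equation}
If $Z'$ is a double event, then
\begin{align}
\iint_{\rm irr}\PP[Z']&\lesssim\e\eta^{1/6}\Psi(Z),\label{s2}\\
\iint_{\rm reg}\big(\PP[Z']-\PP[Z'(\tau_0)]\big)_+&\lesssim\e^{11/10}.\label{s3}
\end{align}
\end{prop}

\begin{proof}[Proof of Proposition \ref{rec}]
For a safe double event $Z$, \eqref{Duh} and Lemma \ref{closure} give $\PP[Z]\le\sum_{Z'}\int_0^\tau ds\int d\kappa\,\PP[Z']$. By \eqref{s2}, \eqref{s3} and Lemma \ref{iter}, $\PP[Z]\lesssim\e\eta^{1/6}\Psi(Z)$. Using \eqref{s2} and \eqref{s3} once more, we get
\begin{equation}\label{double}
\iint\PP[Z']\lesssim\e\eta^{1/6}\Psi(Z)
\end{equation}
for every safe state $Z$ and every double event $Z'$ among its successors.

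Now let $Z=(z,y)$ be safe, and define
\[
\sD(z;y,y'):=G(z+y+y')-G(z+y)-G(z+y')+G(z).
\]
By the block decomposition, this vanishes unless a double event occurs among $z,y,y'$. The terms of \eqref{Duh} for $H=\sD(z,y)$ are
\[
\begin{array}{ll}
\text{entry at }y:&\sD(z,y^1)+\sD(z,y^2)-\sD(z,y^0)+\sD(z;y^1,y^2),\\
\text{exit at }y:&\sD(z,y)+\sD(z;y,y^3),\\
\text{entry at }z:&\sD(z^1,y)+\sD(z^1;y,z^2),\\
\text{exit at }z:&\sD(z,y)+\sD(z;y,z^3).
\end{array}
\]
None is omitted, by \eqref{safe}. The second differences are bounded by \eqref{double}.

Each first difference concerns a successor pair $\{p,c\}$ and carries one superfluous factor $\chi$, centred at distance $\e$ from $p$. Removing this factor always costs $\tO(\e)$, hence $\tO(\e\eta^{1/2})$ over the irregular transitions. For a regular transition, we bound the cost by $2V$ times the probability that $p\sim c$ while the gas has a particle $\zeta$ within $2\e$ of $p$. In the gas without $\zeta$ this implies $\zeta\sim c$ or $\{\zeta,p\}\sim c$. By \eqref{GNZ} and Lemma \ref{cluster}(iii), the cost is $\tO(\e^{11/10})$.

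The first differences now add up to $(K-\bar\lambda)r$. Subtracting the equation for $r_0$,
\[
r_1(\tau;Z)=\int_0^\tau(K-\bar\lambda)r_1(\tau-s;Z(s))\,ds+\tO(\e\eta^{1/6}\Psi(Z)).
\]
On the irregular transitions in $K$ we use $|r_1|\lesssim q$ and \eqref{s1}. The regular ones lead to safe pairs. Lemma \ref{iter} gives $|r_1|\lesssim\e\eta^{1/6}\Psi$ on safe pairs.

Finally, outgoing twins with relative speed at least $\eta$ are safe after a time $\tau_0$. The other twins contribute $\tO(\e\eta^2)$ to $R^{\rm rec}$, because $|r_1|\lesssim q$.
\end{proof}

\subsection{Geometrical estimates}
We prove Proposition \ref{step}. The probes of $Z(s)$ are called \emph{old}.

\begin{proof}[Proof of \eqref{s1}]
By (S1), two old probes are within $\eta^2$ of each other during a total time $O(\eta)$. Fix any other $s$. Discard the directions $\omega$ such that some old $g_{ab}$ has a component smaller than $\eta^{3/2}$, or some old $x_{ab}$ has a component smaller than $\eta^{5/2}$, in the basis $(\omega,\omega^\perp)$. They have measure $O(\eta^{1/2})$.

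For the remaining $\omega$, each new quantity in (S2) and (S3) is, by \eqref{rect}, a polynomial of degree at most two in $(r_1,r_2)$. It has a nonconstant monomial whose coefficient is $\pm1$ or, up to $O(\e)$, one of the above components. This coefficient has modulus at least $\eta^3$, so the polynomial is smaller than $\eta^4$ on a set of measure $\tO(\eta^{1/2})$. Condition (S1) fails on a set of measure $\tO(\eta)$. This proves the first bound.

The second bound is immediate for an old edge. For a new edge it follows from H\"older's inequality, with exponents $3$ and $3/2$, and from \eqref{riesz}.
\end{proof}

\begin{proof}[Proof of \eqref{s3}]
Apply \eqref{Duh} to $Z'$ with $\sigma=\tau_0$, or with $\sigma$ equal to the horizon if this is shorter. We must bound the entries during this time. All the distances in $Z'$ are at least $\eta^2/2$, except between the new twins. Every edge has $h=0$ and $q\le2\e/\eta$.

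For an entry at a probe which is not a new twin, keep one edge and use \eqref{e1} or \eqref{e2}. By Proposition \ref{pair} and \eqref{aim}, the contribution is $\tO(\tau_0\e\eta^{-2})$.

Consider an entry at $a$, where $(a,b)$ are the new twins, created from the old probe $p$. Either the event is $\cT(a,b;c)$, or it has an edge different from $\{a,b\}$. From the formulas for $\Delta^+$ it implies one of two things. The first is that an edge not containing $a$ or $b$ touches in $\Xi$, which contributes $\tO(\tau_0\e/\eta)$. The second is that $B\sim c$ for some probe $c\ne a,b$, where $B$ is $\{a^0\}$, $\{a^0,b\}$, $\{a^1,a^2\}$ or $\{a^1,a^2,b\}$. The last set occurs only for $\cT(a,b;c)$, and then the twins are outgoing. So $B$ is a local cluster around $p$. Lemma \ref{cluster}(iii) applies, by regularity and \eqref{safe}.
\end{proof}

\begin{proof}[Proof of \eqref{s2}]
Let $a=(x_a,v)$ be the probe whose children are created. Call a pair \emph{critical} if $h=1$ or if its relative speed is at most $\e^{1/2}$. Old pairs are not critical. For an old probe $b\ne a$, set
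\[
\ell_b=|x_{ab}|,\qquad\delta_b=CV\e/\ell_b\le\delta:=\e^{1/10}\eta^{-2},\qquad\text{so that }\int_0^T\delta_b\,ds\lesssim\e/\eta .
\]
A child with $h(a^j,b)=1$ has its velocity $w$ in the $\delta_b$-neighbourhood $S_b$ of $\mathcal R(a,b)$. If the pair is critical, $w$ is in the $\delta$-neighbourhood. In both cases $|w-v|\ge\eta^5/2$ by \eqref{safe}. So the densities \eqref{kern} are $\tO(\eta^{-5})$ there, and this child is not critical with its outgoing twin.

By Propositions \ref{pair} and \ref{triple},
\[
\PP[Z']\lesssim\sum_{\rm edges}\big(q+\e^{1/2}h\big)+\ind_{\mathcal A}.
\]
For an event $\cJ$, the set $\mathcal A$ is defined by $h=1$ on both edges. For an event $\cT$, it is defined by $h=1$ on the edge and by one of the four pairs in Proposition \ref{triple} being critical. The sum is controlled by \eqref{s1} and \eqref{aim}, so it suffices to show that $\iint\ind_{\mathcal A}\lesssim\e^{1.03}$.

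On $\mathcal A$ there is an edge $\{a^j,b\}$, with $b\neq a$ old, such that $h(a^j,b)=1$. There are three cases. With one exception treated directly, we bound the $\kappa$-measure at time $s$ by $\tO(\delta_b\delta^{1/2}\eta^{-10})$, whose time integral is $\tO(\e^{1.03})$.

\smallskip
\noindent$\bullet$ \emph{The same child is critical with an old probe $d\ne a,b$.} The part of $S_b$ within $\e^{1/2}$ of $v_d$ has area $O(\delta_b\e^{1/2})$. Otherwise $w\in S_b\cap S_d$, a set of area $\tO(\e^2/|x_{ab}\wedge x_{ad}|)$. If both pairs $\{a,b\}$ and $\{a,d\}$ are radial, (S2) gives $|x_{ab}\wedge x_{ad}|\ge\eta^5\ell_b\ell_d$, which is enough.

If one pair is not radial, the area is also $\tO(\e\eta^{-5})$. Now $x_{ab}\wedge x_{ad}$ is a quadratic polynomial in $s$ with leading coefficient at least $\eta^4$ in modulus. It exceeds $\e^{1/2}$ in modulus outside a set of times of measure $O(\e^{1/4}\eta^{-2})$. The total contribution is $\tO(\e^{5/4}\eta^{-12})$.

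\smallskip
\noindent$\bullet$ \emph{A second child is critical with an old probe $d\neq a$.} For $\cJ$ both pairs have $h=1$, so their roles can be exchanged. For $\cT$ we have $d=b$, and the children are $a^1,a^2$.

Suppose that one child is $a^0$, and call its target $b$. The event $w_0\in S_b$ has measure $\tO(\delta_b)$. Given $w_0$, the other velocity moves uniformly with $\omega$ on the circle of diameter $[v,w_0]$. This gives a further factor $C(\delta/\eta^5)^{1/2}$.

Suppose that the children are $a^1,a^2$, so that $w_1-v\perp w_2-v$. If $\{a,b\}$ and $\{a,d\}$ were both radial, these two vectors would be parallel to $g_{ab}$ and $g_{ad}$ up to angles $O(V\delta/\eta)$. This is impossible if $b=d$, and it contradicts (S2) otherwise. So we may assume that $\{a,d\}$ is not radial. Given the first child, the second velocity ranges over a line through $v$. The axis of $S_d$ is at distance at least $\eta^5$ from $v$, so only a segment of length $\tO(\delta\eta^{-5})$ is allowed.

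\smallskip
\noindent$\bullet$ \emph{The event is $\cT(a^j,b;c)$, and an outgoing probe of the collision of $a^j$ and $b$ is critical with $c$.} Write $w=v_b+\varrho n$ with $|n|=1$. Then $n$ is within $C\e/\ell_b$ of $n_0=(x_b-x_a)/\ell_b$. Define the impact angle $\phi$ by $\e\sin\phi=n\wedge(x_b-x_{a^j})$.

For $j=0,3$ we fix $\omega$. For $j=1$ we have $x_{a^j}=x_a$. For $j=2$, the vector $\omega$ is determined by $w$ up to a sign, and its derivative in the angle of $n$ is $O(V\eta^{-5})$. In all cases the derivative of $n\wedge(x_b-x_{a^j})$ in this angle has modulus at least $\ell_b/2$. Hence $dw\le C(\e/\ell_b)\varrho\,d\varrho\,d\phi$.

The outgoing velocities are $u=v_b+\frac\varrho2(n\pm n^\phi)$, where $n^\phi$ is $n$ rotated by $2\phi$. At the time $t_*=\ell_b/\varrho$, both outgoing lines are within $O(\e)$ of $x_b(t_*)=x_a+t_*w+O(\e)$.

If $c$ is old, then $|x_{bc}(t_*)|\ge\tau_0\eta/2$ by \eqref{safe}. So $u$ must lie in a strip of width $\tO(\delta)$ which depends only on $\varrho$. Up to $O(\delta)$, $u$ is the point of angle $2\phi$ on a fixed circle of diameter $\varrho$. The allowed angles have measure $\tO((\delta/\varrho)^{1/2})$, which is enough.

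If $c$ is the other child, then $x_c(t_*)=x_a+t_*v_c+O(\e)$, and criticality implies $|(u-w)\wedge(w-v_c)|\lesssim\delta$. We have $|u-w|=\varrho|\cos\phi|$ or $\varrho|\sin\phi|$, so $|u-w|\le\delta^{1/2}$ only for angles of measure $O(\delta^{1/2}/\varrho)$. For the other angles, $v_c$ lies within $\tO(\delta^{1/2})$ of a line through $w$. But $v_c$ ranges over a line at distance $|w-v|\ge\eta^5/2$ from $w$. So only a segment of length $\tO(\delta^{1/2}\eta^{-5})$ is allowed.
\end{proof}

\section{Asymptotics of the ring term}\label{S6}

\begin{prop}\label{ring}
For $1\le t\le T$,
\[
\int_0^t\langle\psi_{t-\tau},R^{\rm ring}(\tau)\rangle\,d\tau=\frac{\e}{8\pi(D+\nu)t}+O\Big(\e t^{-3/2}+\e\lge^Ce^{-\gamma t}\Big).
\]
\end{prop}

\subsection{The two-particle semigroup}
We work in the variables $(X,v,w)$, with $X=x_z-x_y$, and in the space $\mathcal H=L^2(dX\,M(v)dv\,M(w)dw)$. By \eqref{kern} and Schur's test with the weight $M^{-1/2}$, the operator $K$ is bounded on $\mathcal H$. Let $U_0(s)$ and $U(s)$ be the semigroups generated by $(v-w)\cdot\nabla_X-\bar\lambda$ and by $(v-w)\cdot\nabla_X-\bar\lambda+K$. For a function $f$ of one velocity, define the measures
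\[
\Gamma^\pm f(X,v,w):=\int((v-w)\cdot\omega)_+\big(f(v')-f(v)\big)\,\delta(X\mp\e\omega)\,d\omega .
\]
Equation \eqref{r0} says that $r_0(\tau)=\e\int_0^\tau U(s)\Gamma^-u_0(\tau-s)\,ds$. Exchanging incoming and outgoing velocities gives $\langle\psi,\fB f\rangle=\langle\Gamma^+\psi,f\rangle$. Hence the integral in Proposition \ref{ring} equals
\begin{equation}\label{ringf}
\e\int_{s_1+s+s_2=t}\big\langle\Gamma^+\psi_{s_1},U(s)\Gamma^-u_0(s_2)\big\rangle\,ds_1ds_2,
\end{equation}
understood through the series of $U$ in powers of $K$.

After Fourier transform in $X$, $U(s)$ becomes $U_k(s)=e^{s(L+ik\cdot v)}\otimes e^{sA_{-k}}$, where
\[
A_kf(w)=ik\cdot wf+\int\Big(f(w')-f(w)+e^{i\e k\cdot\omega}\big(f(w_*')-f(w_*)\big)\Big)d\kappa_w .
\]

\begin{lemma}\label{semi}
For all $k\in\R^2$ and $s\ge0$, $\|U_k(s)\|\le Ce^{-\gamma s\min(1,|k|^2)}$.
\end{lemma}
\begin{proof}
Write $\rho=\int fM$ and $j=\int vfM$. For the first factor we use the method of \cite{DMS}. If $\dot f=Lf+ik\cdot vf$, then
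\[
\tfrac d{ds}\|f\|^2\le-\gamma\|f-\rho\|^2,\qquad\dot\rho=ik\cdot j,\qquad\tfrac d{ds}j=i\rho k+O\big((1+|k|)\|f-\rho\|\big).
\]
So for small $\beta>0$ the equivalent squared norm $\|f\|^2+\beta(1+|k|^2)^{-1}\operatorname{Re}(i\bar\rho\,k\cdot j)$ decays at a rate $\gamma|k|^2/(1+|k|^2)$.

The second factor is bounded, by a linearized form of the $H$-theorem for the Enskog equation \cite{Re}. Let $\dot f=A_kf$ and $\Phi=f(w)+e^{i\e k\cdot\omega}f(w_*)$, and let $\Phi'$ be the same expression with outgoing velocities. Write $\int\omega e^{i\e k\cdot\omega}d\omega=i\alpha k$, where $\alpha$ is real and $|\alpha|\le\pi\e$. Exchanging the two particles gives
\[
\tfrac d{ds}\|f\|^2=\operatorname{Re}\int\bar\Phi(\Phi'-\Phi)\,d\kappa_wM\,dw\le\tfrac12\int(|\Phi'|^2-|\Phi|^2)\,d\kappa_wM\,dw=-2\alpha\,k\cdot\operatorname{Im}(\bar\rho j).
\]
Also $\dot\rho=i(1+\alpha)k\cdot j$. Therefore $\|f\|^2-\frac\alpha{1+\alpha}|\rho|^2$ does not increase.
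\end{proof}

\begin{lemma}\label{smooth}
Let $|f|\le1+|v|^2$ and $\beta=1/\lge$. Then
\[
\|KU_0(s)\Gamma^-f\|_{\mathcal H}+\|K^*U_0(s)^*\Gamma^+f\|_{\mathcal H}\le C\lge\,s^{\beta-1}e^{-\gamma s}.
\]
\end{lemma}
\begin{proof}
Let $\mu_\e$ be the uniform probability on the circle of radius $\e$. Then
\[
|U_0(s)\Gamma^-f|\le Ce^{-\gamma s}(1+|v|+|w|)^3\,\mu_\e(X+s(v-w)).
\]
Each part of $K$ acts on one velocity, say $w$, with a kernel bounded as in \eqref{kern}. It shifts $X$ by $0$, or by $\e\omega$ with $\omega$ an independent variable, or by $\pm\e(w'-w)^\perp/|w'-w|$. The same is true of $K^*$, by reversibility. In each case the map $w'\mapsto sw'+\text{shift}$ is injective with Jacobian $s^2$.

The result is therefore bounded by $e^{-\gamma s}\mu_\e*F$, where for $2/p=1+\beta$,
\[
\|F(\cdot,v,w)\|_{L^p}\le Cs^{\beta-1}\sum_j\big\|\mathsf k_j(w,\cdot)(1+|v|+|\cdot|)^3\big\|_{L^p}\le C\lge\,s^{\beta-1}(1+|v|+|w|)^C.
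\]
Since $|\hat\mu_\e(k)|\le C(\e|k|)^{-1/2}$, Sobolev's inequality shows that convolution with $\mu_\e$ maps $L^{4/3}$ to $L^2$ with norm $C\e^{-1/2}$. By interpolation it maps $L^p$ to $L^2$ with norm $C\e^{-\beta}\le C$.
\end{proof}

\subsection{Hydrodynamic modes}
\begin{proof}[Proof of Proposition \ref{ring}]
Fix a small constant $k_0$. We first show that only the frequencies $|k|\le k_0$ matter in \eqref{ringf}. With convolutions in time,
\[
U=U_0+U_0*KU_0+U_0K*U*KU_0 .
\]
The first term contributes zero, because outgoing twins do not meet. The second contributes $O(\e\lge^Ce^{-\gamma t}+\e^2)$, by \eqref{aim} and \eqref{Harris}. The parts $|k|\le k_0$ of these two terms contribute $O(\e e^{-\gamma t})$, since $\|U_0(s)\|\le e^{-\gamma s}$. The part $|k|>k_0$ of the third term contributes $O(\e\lge^4e^{-\gamma t})$, by Lemmas \ref{semi} and \ref{smooth} and Plancherel's formula. Up to these errors, \eqref{ringf} is equal to its part $|k|\le k_0$.

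In this part we may set $\e=0$ in $\Gamma^\pm$ and $A_k$, and replace $u_0(s_2)$ by $\psi_{s_2}$, at a cost $O(\e^2t)$. The region $s<t/2$ contributes $O(\e e^{-\gamma t})$. We are left with $\e\int_{s\ge t/2}I\,ds_1ds_2$, where
\[
I=\int_{|k|\le k_0}\big\langle\Gamma\psi_{s_1},\ e^{s(L+ik\cdot v)}\otimes e^{s(\cL-ik\cdot w)}\ \Gamma\psi_{s_2}\big\rangle\frac{dk}{(2\pi)^2}
\]
and $\Gamma f(v,w)=\int((v-w)\cdot\omega)_+(f(v')-f(v))\,d\omega$.

Multiplication by $k\cdot v$ is bounded relative to $L$ and $\cL$, so analytic perturbation theory applies for small $k_0$ \cite{Ka}. It gives the classical expansions of \cite{EP}:
\begin{align*}
e^{s(L+ik\cdot v)}&=e^{-D|k|^2s}\langle1,\cdot\rangle+O\big((|k|+|k|^3s)e^{-\gamma|k|^2s}+e^{-\gamma s}\big),\\
e^{s(\cL-ik\cdot w)}&=\sum_le^{\xi_ls}\langle f_l,\cdot\rangle f_l+O\big(|k|+|k|^3s+e^{-\gamma s}\big).
\end{align*}
With $\hat k=k/|k|$ and some constants $\nu_0,\nu_1\ge0$, the four modes are
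\[
\begin{array}{lll}
\text{shear:}&f_l=\hat k^\perp\cdot w,&\xi_l=-\nu|k|^2,\\
\text{heat:}&f_l=(|w|^2-4)/\sqrt8,&\xi_l=-\nu_0|k|^2,\\
\text{sound:}&f_l=|w|^2/4\pm\hat k\cdot w/\sqrt2,&\xi_l=\mp i\sqrt2|k|-\nu_1|k|^2.
\end{array}
\]

Each $f_l$ is a collision invariant, so $\Gamma\psi_s$ is orthogonal to $f_l(v)+f_l(w)$. Moreover $\psi_s$ is $v\cdot\mathsf e_1$ times a radial function. Therefore
\[
\langle\Gamma\psi_s,1\otimes f_l\rangle=-\langle L\psi_s,f_l\rangle=-C_0'(s)\langle v\cdot\mathsf e_1,f_l\rangle .
\]
Up to $O(e^{-\gamma(s_1+s_2)}s^{-3/2})$, we obtain
\[
I=C_0'(s_1)C_0'(s_2)\int_{\R^2}\Big((\hat k^\perp\cdot\mathsf e_1)^2e^{-(D+\nu)|k|^2s}+(\hat k\cdot\mathsf e_1)^2\cos(\sqrt2|k|s)e^{-(D+\nu_1)|k|^2s}\Big)\frac{dk}{(2\pi)^2}.
\]
The second term is $O(s^{-3/2})$ after an integration by parts in $|k|$. The first equals $1/(8\pi(D+\nu)s)$. Finally $C_0'$ decays exponentially and $\int_0^\infty C_0'=-1$, so integrating over $s_1$ and $s_2$ gives the result.
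\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Insert Propositions \ref{loc}, \ref{rec} and \ref{ring} in \eqref{decomp}, and use \eqref{Harris}. The three remainders contribute
\[
O\big(\e\lge^Ce^{-\gamma t}\big)+O\big(e^{CVT}\e^{1+1/6000}\big).
\]
The last term is smaller than $\e T^{-3/2}$ for small $\e$, and the theorem follows.
\end{proof}

\end{document}
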